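\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{enumitem}
\setlist{itemsep=0pt, topsep=0pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\gc}{\mathrm{gc}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\tbf}[1]{\textbf{#1}}

\title{Covering Gallai-colored graphs and dominating digraphs without directed triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gy\'arf\'as, Simonyi, and T\'oth (2012) proved that an edge-colored graph with independence number $\alpha$ and no rainbow triangle can be covered by a number of monochromatic components that depends only on $\alpha$. They also bounded the domination number of digraphs with no directed triangle in terms of $\alpha$. Harutyunyan, Le, Newman, and Thomass\'e (2018) improved the latter bound to $\alpha\cdot\alpha!$ and conjectured that a polynomial suffices.

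We disprove this conjecture and show that both functions are quasi-polynomial: they lie between $\exp(c\log^2\alpha/\log\log\alpha)$ and $\exp(C\log^3\alpha)$. For the lower bound we construct $N$-vertex digraphs with no directed triangle in which every acyclic set has at most $\exp(O(\sqrt{\log N\log\log N}))$ vertices. This disproves the directed Erd\H{o}s--Hajnal conjecture of Harutyunyan and McDiarmid, and is best possible apart from the factor $\log\log N$.
\end{abstract}

\section{Introduction}

A \tbf{Gallai coloring} of a graph is a coloring of its edges, with any number of colors, in which no triangle receives three colors. For a positive integer $\alpha$, the \tbf{Gallai cover number} $\gc(\alpha)$ is the least $s$ such that the vertices of every Gallai-colored graph $G$ with $\alpha(G)\le\alpha$ can be covered by at most $s$ monochromatic components. Single vertices count as components.

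If only $r$ colors are used, then $r\alpha(G)$ monochromatic stars cover $G$, with or without rainbow triangles. Bal and DeBiasio \cite{BD} showed that far fewer components suffice in random graphs and in graphs of large minimum degree. For Gallai colorings it is the dependence on $r$ that disappears. Every Gallai-colored complete graph has a monochromatic spanning tree (see \cite{GSi}), so $\gc(1)=1$. Gy\'arf\'as and S\'ark\"ozy \cite{GSa} proved that in general some monochromatic component contains a $1/(\alpha^2+\alpha-1)$ fraction of the vertices, and their examples give $\gc(\alpha)=\Omega(\alpha^2/\log\alpha)$. The covering problem was then treated in \cite{GST}.

\begin{theorem}[Gy\'arf\'as, Simonyi, T\'oth 2012]\label{thm:GST}
For all $\alpha\ge1$, $\gc(\alpha)$ is finite.
\end{theorem}

Their proof gives $\gc(\alpha)\le\exp(O(\alpha\log\alpha))$. This leaves the range from nearly quadratic to superexponential.

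\subsection{Domination}

The heart of Theorem \ref{thm:GST} is a statement about digraphs. All our digraphs are finite and have no loops, parallel arcs, or directed $2$-cycles. A digraph is \tbf{$C_3$-free} if it has no directed triangle; transitive triangles are allowed. The \tbf{domination number} $\gamma(D)$ is the least size of a set $S$ such that every vertex outside $S$ has an in-neighbor in $S$. Let $\dom(\alpha)$ be the maximum of $\gamma(D)$ over all $C_3$-free digraphs whose underlying graph has independence number at most $\alpha$.

The finiteness of $\dom(\alpha)$ was proved in \cite{GST}. Harutyunyan, Le, Newman, and Thomass\'e \cite{HLNT1} showed that $\dom(\alpha)\le\alpha\cdot\alpha!$, and that the fractional domination number of any digraph is at most $2\alpha$. They proposed the following (see \cite{HLNT1,HLNT2}).

\begin{conjecture}[Harutyunyan, Le, Newman, Thomass\'e]\label{con:HLNT}
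There exists $\ell$ such that $\dom(\alpha)\le\alpha^\ell$ for all $\alpha\ge1$.
\end{conjecture}

Our main result disproves Conjecture \ref{con:HLNT}. It also replaces both superexponential upper bounds by a quasi-polynomial one.

\begin{theorem}\label{thm:main}
There exist $c,C>0$ such that for all sufficiently large $\alpha$,
\[
\exp\left(\frac{c\log^2\alpha}{\log\log\alpha}\right)\le\dom(\alpha)\le\gc(\alpha)\le\exp\left(C\log^3\alpha\right).
\]
\end{theorem}

Thus a Gallai-colored graph always has a component containing an $\Omega(\alpha^{-2})$ fraction of its vertices, and yet no polynomial number of components need cover it.

\subsection{Large acyclic sets}

A set of vertices is \tbf{acyclic} if it contains no directed cycle. Write $a(D)$ for the size of a largest acyclic set in $D$. The Erd\H{o}s--Hajnal conjecture \cite{EH} is equivalent to the restriction of the next statement to tournaments $D$.

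\begin{conjecture}[Harutyunyan, McDiarmid (see \cite{HLNT2})]\label{con:HM}
For every tournament $T$ there exists $\epsilon>0$ such that every $N$-vertex digraph $D$ with no copy of $T$ satisfies $a(D)\ge N^\epsilon$.
\end{conjecture}

The case of the directed triangle, which is trivial for tournaments, was singled out in \cite{HLNT2}. We show that the conjecture already fails there. This is the source of the lower bound in Theorem \ref{thm:main}.

\begin{theorem}\label{thm:acyclic}
There exists $K$ such that for all sufficiently large $N$ there is a $C_3$-free digraph $H$ on $N$ vertices with
\[
a(H)\le\exp\left(K\sqrt{\log N\log\log N}\right).
\]
\end{theorem}

Every $C_3$-free digraph on $N$ vertices has an acyclic set of size $\exp(\Omega(\sqrt{\log N}))$, as we recall in Observation \ref{obs:EH}. Independent sets are acyclic, and any partition of $H$ into acyclic sets has at least $N/a(H)$ parts. So Theorem \ref{thm:acyclic} also shows that the dichromatic number of $C_3$-free digraphs, which is bounded in terms of $\alpha$ by \cite{HLNT2}, is not bounded by a polynomial in $\alpha$. Our digraphs are sparse, so they say nothing about the Erd\H{o}s--Hajnal conjecture itself.

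\section{Overview and notation}

\subsection{Overview}

Our arguments resemble two devices of Bal and DeBiasio.

Their covers \cite[Section 4.1]{BD}, which refine an argument of Haxell and Kohayakawa \cite{HK}, consist of trees of radius two and are built in rounds. In each round, either a random choice completes the cover, or a badly covered vertex becomes a new root and the working set shrinks into its neighborhood. The number of colors limits the number of rounds. Our upper bound also proceeds in rounds, but we have no bound on the number of colors. Instead, the vertices missed by a random sample are used to double the size of an independent set, so there are only about $\log_2\alpha$ rounds. For this the sample and the vertices it misses must come from the same distribution. We arrange that with a fixed point, an idea we take from the work of Colinot and Newman \cite{CN} on domination.

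Their example in \cite[Section 3.2]{BD} indexes the vertices by binary strings, lets a single coordinate decide each edge, and provides for every small selection of components a vertex that it misses. Our lower bound has the same outline. The first coordinate at which two strings differ decides their adjacency through a sparse expander on random labels. We then delete the few arcs that could close a directed triangle at an earlier coordinate. Placing expanders at all scales of a binary hierarchy is in the spirit of a construction of Fox \cite{Fox}, and our union bound uses small fingerprints as in Kleitman and Winston \cite{KW}. The missed vertices are supplied by a theorem of Anbalagan, Huang, Lovett, Norin, Vetta, and Wu \cite{AHLNVW}.

Section \ref{sec:ex} relates $a(D)$, $\dom(\alpha)$, and $\gc(\alpha)$ to one another. Section \ref{sec:random} constructs the expander, and Section \ref{sec:acyclic} proves Theorem \ref{thm:acyclic}. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, and Section \ref{sec:open} lists what remains open.

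\subsection{Notation}

We write $u\to v$ for an arc, and $N^+(v)$ and $N^-(v)$ for the out- and in-neighborhood of $v$. The independence number $\alpha(D)$ is that of the underlying graph.

A \tbf{multipartite digraph} is a digraph with a partition of its vertices into independent sets, called \tbf{classes}. A set is \tbf{scattered} if it is independent and has at most one vertex in each class. For a set $S$ of vertices, $\cl(S)$ consists of all vertices in the classes that meet $S$, together with all out-neighbors of these vertices. Note that $\cl(S\cup S')=\cl(S)\cup\cl(S')$.

For a weight function $\mu$ we put $\mu(U)=\sum_{u\in U}\mu(u)$. Logarithms without a subscript are natural.

\section{Examples and observations}\label{sec:ex}

\subsection{Lower bounds on the domination number}

We use the following result, which is derived in \cite{AHLNVW} from a theorem of Haight \cite{Hai} in additive number theory.

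\begin{theorem}[Anbalagan, Huang, Lovett, Norin, Vetta, Wu 2015]\label{thm:girth}
For all positive integers $k$ and $l$ there is a finite nonempty digraph in which every directed cycle has length at least $k$ and every set of at most $l$ vertices has a common in-neighbor.
\end{theorem}

\begin{example}\label{ex:blowup}
For every $C_3$-free digraph $H$ on $N$ vertices there is a $C_3$-free digraph $D$ with $\alpha(D)\le a(H)$ and $\gamma(D)\ge N$.
\end{example}

\begin{proof}
Let $J$ be given by Theorem \ref{thm:girth} with $k=N+3$ and $l=N$. The vertex set of $D$ is $V(H)\times V(J)$. Put a transitive tournament on each fiber $\{t\}\times V(J)$. For each arc $s\to t$ of $H$ and all $x,y\in V(J)$, add the arc $(s,x)\to(t,y)$ unless $y\to x$ in $J$.

A directed triangle of $D$ cannot lie in one fiber. If it met two or three fibers, it would give a directed cycle of length two or three in $H$. So $D$ is $C_3$-free.

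An independent set of $D$ has at most one vertex in each fiber. Suppose that it contains $(t_1,x_1),\dots,(t_r,x_r)$, where $t_1\to\dots\to t_r\to t_1$ is a cycle of $H$. Then $x_{i+1}\to x_i$ in $J$ for all $i$ modulo $r$. So $J$ has a directed cycle of length at most $r\le N$, a contradiction. Hence $\alpha(D)\le a(H)$.

Finally, a set $S$ of fewer than $N$ vertices misses some fiber $\{t\}\times V(J)$. Let $y$ be a common in-neighbor in $J$ of the second coordinates of $S$. Then $(t,y)$ is outside $S$ and has no in-neighbor in $S$.
\end{proof}

\subsection{Colorings and digraphs}

The next two observations are the two directions of the correspondence used in \cite{GST}. Let $h(\beta)$ be the least $s\ge1$ such that every $C_3$-free multipartite digraph $D$ with no scattered set of size $\beta+1$ has a set $S$ with $|S|\le s$ and $\cl(S)=V(D)$.

\begin{observation}\label{obs:domgc}
For all $\alpha\ge1$, $\dom(\alpha)\le\gc(\alpha)$.
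\end{observation}

\begin{proof}
Let $D$ be a nonempty $C_3$-free digraph. Form $G$ from its underlying graph by adding a vertex $o$ adjacent to everything, so that $\alpha(G)=\alpha(D)$. For each $u\in V(D)$, give color $u$ to the edges from $u$ to $N^+(u)\cup\{o\}$. A triangle $ouv$ with $u\to v$ has two edges of color $u$, and so does a transitive triangle with source $u$. Thus the coloring is Gallai. Every monochromatic component lies in a set $\{o,u\}\cup N^+(u)$, so a cover needs at least $\gamma(D)$ components.
\end{proof}

\begin{observation}\label{obs:gch}
For all $\alpha\ge1$, $\gc(\alpha)\le\alpha\, h(\alpha)$.
\end{observation}

\begin{proof}
Let $G$ be Gallai-colored with $\alpha(G)\le\alpha$. The closed neighborhoods of the vertices of a maximal independent set cover $G$. So it is enough to cover one closed neighborhood $\{o\}\cup N(o)$ by $h(\alpha)$ components.

Let $A_i$ be the set of vertices joined to $o$ in color $i$. For $i\ne j$, an edge between $A_i$ and $A_j$ has color $i$ or $j$. Direct it away from the class whose color it has. This defines a multipartite digraph on $N(o)$ whose scattered sets are independent in $G$. It is $C_3$-free, since a directed triangle would receive three colors. The component of color $i$ through $o$ contains $A_i$ and all out-neighbors of its vertices, and the claim follows.
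\end{proof}

\subsection{Pairs with arcs in one direction}

\begin{lemma}\label{lem:pair}
Let $D$ be a $C_3$-free multipartite digraph with no scattered set of size $\beta+1$. Let $\mu$ be a nonnegative weight function on $V(D)$, and let $U\subseteq V(D)$ have positive weight. Then there are $A,B\subseteq U$, not necessarily disjoint, such that $\mu(A),\mu(B)\ge\mu(U)/(6\beta)$ and no arc goes from $B$ to $A$.
\end{lemma}

\begin{proof}
Put $\tau=\mu(U)/(6\beta)$. If some class meets $U$ in weight at least $\tau$, let both $A$ and $B$ be this intersection. So assume that no class does.

Let $W$ be the set of $y\in U$ with $\mu(N^-(y)\cap U)<\tau$. Consider the sum of $\mu(x)\mu(y)$ over all $(x,y)\in W^2$ such that $x$ and $y$ are adjacent or in the same class, including $x=y$. By the Motzkin--Straus theorem \cite{MS}, in a graph with independence number at most $\beta$ the ordered pairs of equal or adjacent vertices carry at least a $1/\beta$ fraction of the product weight. So the sum is at least $\mu(W)^2/\beta$. If $\mu(W)>0$, then it is also less than $2\tau\mu(W)+\tau\mu(W)$. Hence $\mu(W)<3\tau\beta=\mu(U)/2$.

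The same holds with out-neighborhoods in place of in-neighborhoods. So for some $y\in U$, both $A=N^-(y)\cap U$ and $B=N^+(y)\cap U$ have weight at least $\tau$. An arc from $B$ to $A$ would form a directed triangle with $y$.
\end{proof}

The argument of Erd\H{o}s and Hajnal \cite{EH} now shows that Theorem \ref{thm:acyclic} is nearly optimal.

\begin{observation}\label{obs:EH}
If $D$ is a $C_3$-free digraph on $N\ge1$ vertices and $a=a(D)$, then $N<12a^2(12a)^{\log_2a}$. In particular, $a\ge\exp(\Omega(\sqrt{\log N}))$.
\end{observation}

\begin{proof}
Given $U$ with $|U|\ge12a^2$, apply Lemma \ref{lem:pair} with singleton classes, unit weights, and $\beta=a$. The set $A\cap B$ is independent, so it has at most $a$ vertices. Thus $A$ and $B\setminus A$ are disjoint sets of size at least $|U|/(12a)$, with no arc from the second to the first. If the stated bound fails, then we can split $V(D)$ recursively in this way to depth $\lfloor\log_2a\rfloor+1$. One vertex from each final part gives an acyclic set of size greater than $a$.
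\end{proof}

\section{Lemmas for random graphs}\label{sec:random}

\begin{lemma}\label{lem:expander}
Let $R$ be a sufficiently large integer and let $q=R^{30}$. There is a digraph $\Gamma$ on a set $F$ of $q$ vertices such that
\begin{enumerate}[label=(\roman*)]
\item every vertex has at most $R^4$ neighbors,
\item for all $X,Y\subseteq F$ with $|X|,|Y|\ge q/R$, there is an arc from $X$ to $Y$, and
\item every nonempty $Z\subseteq F$ with $|Z|\le R^{18}$ spans fewer than $3|Z|/2$ arcs.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $G(q,p)$ with $p=R^3/q$, and orient its edges independently and uniformly at random. Property (i) fails with probability at most $q\binom{q}{R^4}p^{R^4}\le q(e/R)^{R^4}=o(1)$.

Sets $X$ and $Y$ as in (ii) have disjoint subsets of size at least $q/(3R)$. So (ii) fails with probability at most
\[
4^q\exp\left(-\frac p2\cdot\frac{q^2}{9R^2}\right)=4^qe^{-Rq/18}=o(1).
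\]

For $1\le z\le R^{18}$ put $b=\lceil3z/2\rceil$. Since $zp<1$, the expected number of $z$-sets spanning at least $b$ arcs is at most
\[
\binom qz\binom{\binom z2}{b}p^b\le\left(\frac{eq}{z}\right)^z(zp)^{3z/2}=\left(eqp^{3/2}z^{1/2}\right)^z\le\left(eR^{-3/2}\right)^z.
\]
The sum over $z$ is $o(1)$, which gives (iii).
\end{proof}

Say that $x,x'\in F$ \tbf{conflict} if $\Gamma$ has a directed path of length two from one of them to the other. By (i), each vertex conflicts with at most $R^8$ others. No vertex conflicts with itself, since $\Gamma$ has no directed $2$-cycle. The next lemma removes all conflicts from a small set at a cost that does not depend on $R$.

\begin{lemma}\label{lem:clean}
Let $X\subseteq F$ with $|X|\le R^{13}$, and let $w$ be a nonnegative weight function on $X$. Then there is $X^*\subseteq X$ with $w(X^*)\ge w(X)/56$ in which no two vertices conflict.
\end{lemma}

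\begin{proof}
Let $Z$ consist of $X$ and all its neighbors, so that $|Z|\le R^{18}$. By (iii), every nonempty subset of $Z$ has a vertex with at most two neighbors in that subset. Deleting such vertices one at a time, we assign each arc inside $Z$ to one of its ends, its \tbf{owner}, so that every vertex owns at most two arcs.

Every conflict inside $X$ comes from a path $x\to y\to x'$ with $y\in Z$. Call this path of \tbf{type $i$} if $y$ owns exactly $i$ of its two arcs. Let $M$ be the graph on $X$ whose edges are the pairs joined by a path of type $1$ or $2$.

Let $X'\subseteq X$ be nonempty. A path of type $1$ consists of an arc owned by one of its ends and an arc owned by its middle vertex. So at most $4|X'|$ such paths have both ends in $X'$. Next, let $Y$ be the set of middle vertices of the paths of type $2$ with both ends in $X'$. Each vertex of $Y$ is the middle of only one such path, and $X'\cup Y$ spans the $2|Y|$ arcs owned by $Y$. By (iii), $2|Y|<\frac32(|X'|+|Y|)$, so $|Y|<3|X'|$.

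Thus every nonempty $X'\subseteq X$ spans fewer than $7|X'|$ edges of $M$. It follows that $M$ is $14$-colorable, so it has an independent set $X_1$ with $w(X_1)\ge w(X)/14$.

Now mark each vertex of $Z$ ``in'' or ``out,'' independently and uniformly at random. Keep $x\in X_1$ if every arc $x\to y$ owned by $x$ has $y$ marked ``in'' and every arc $y\to x$ owned by $x$ has $y$ marked ``out.'' The two ends of a path of type $0$ are never both kept, so no two kept vertices conflict. Each $x\in X_1$ is kept with probability at least $1/4$, so some outcome keeps weight at least $w(X)/56$.
\end{proof}

\section{Digraphs with only small acyclic sets}\label{sec:acyclic}

Throughout this section $m$ is sufficiently large, and
\[
R=2^{\lceil\sqrt{m\log_2m}\,\rceil},\qquad q=R^{30},\qquad \ell=\left\lceil\frac{2m}{\log_2R-1}\right\rceil .
\]
Then $R\ge16m^2$, $\ell\le m$, and $(2/R)^\ell\le4^{-m}$. Let $\Gamma$ and $F$ be given by Lemma \ref{lem:expander}.

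\subsection{The construction}

The vertex set of $H$ is $\{0,1\}^m$. Each vertex $v$ receives \tbf{labels} $f_1(v),\dots,f_m(v)\in F$, which we choose in Lemma \ref{lem:labels}. If $u$ and $v$ first differ in position $j$, then $u\to v$ in $H$ if and only if
\begin{itemize}
\item $f_j(u)\to f_j(v)$ in $\Gamma$, and
\item for all $i<j$, the labels $f_i(u)$ and $f_i(v)$ do not conflict.
\end{itemize}
Since $\Gamma$ has no directed $2$-cycle, neither does $H$.

\begin{observation}\label{obs:free}
For every choice of labels, $H$ is $C_3$-free.
\end{observation}

\begin{proof}
Consider a directed triangle, and let $i$ be the first position in which its three strings do not all agree. Write the triangle as $u\to v\to w\to u$, where $u$ and $v$ agree in position $i$. The last two arcs are decided in position $i$, so $f_i(v)\to f_i(w)\to f_i(u)$. Thus $f_i(u)$ and $f_i(v)$ conflict. As $u$ and $v$ first differ after position $i$, they are not adjacent, a contradiction.
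\end{proof}

\subsection{Choosing the labels}

We will show that a large acyclic set has a large subset on which many labels are predictable. We first specify the allowed predictions and show that random labels defeat all of them.

A \tbf{rule} for position $j$ is a map $\varphi$ from $F^{j-1}$ to the subsets of $F$, of one of the following two kinds.
\begin{enumerate}[label=(\alph*)]
\item The map is constant, and its value has size at most $2q/R$.
\item The map is defined by a set $Z\subseteq F^j$ with $|Z|\le q$, as follows. For $g\in F^{j-1}$, let $T_Z(g)$ be the set of $x\in F$ such that, for every $z\in Z$ with $x\to z_j$, there is $i<j$ for which $g_i$ and $z_i$ conflict. Then $\varphi(g)=T_Z(g)$ if $|T_Z(g)|\le2q/R$, and $\varphi(g)=\emptyset$ otherwise.
\end{enumerate}
The family of rules depends only on $\Gamma$, and not on the labels. A vertex $v$ \tbf{obeys} $\varphi$ if $f_j(v)\in\varphi(f_1(v),\dots,f_{j-1}(v))$. A \tbf{system} is a set of $\ell$ rules for $\ell$ distinct positions.

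\begin{lemma}\label{lem:labels}
The labels can be chosen so that, for every system, fewer than $q^2$ vertices obey all of its rules.
\end{lemma}

\begin{proof}
Choose all labels independently and uniformly from $F$. Each position has at most $2^q+(q^m+1)^q<q^{2mq}$ rules, so there are at most $q^{2m^2q}$ systems. Fix a system and expose the labels of a vertex in increasing order of position. Every value of every rule has size at most $2q/R$, so the vertex obeys the whole system with probability at most $(2/R)^\ell\le4^{-m}$. These events are independent for different vertices. Hence the lemma fails for our random labels with probability at most
\[
q^{2m^2q}\cdot2^{mq^2}\cdot4^{-mq^2}=2^{mq(2m\log_2q-q)}<1.\qedhere
\]
\end{proof}

\subsection{Acyclic sets}

Fix labels as in Lemma \ref{lem:labels}. A position $i$ is \tbf{clean} for a set $U\subseteq V(H)$ if no two vertices of $U$ have conflicting $i$th labels. It is \tbf{settled} for $U$ if all strings in $U$ have the same $i$th digit. Both properties pass to subsets of $U$.

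\begin{lemma}\label{lem:step}
Let $U$ be an acyclic set in $H$ with $|U|\ge4$. Then there are a position $j$ and a set $U^*\subseteq U$ with $|U^*|\ge|U|/(112m)$ such that
\begin{enumerate}[label=(\roman*)]
\item some rule for position $j$ is obeyed by every vertex of $U^*$, and
\item $j$ is clean for $U^*$ but not for $U$, or $j$ is settled for $U^*$ but not for $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $x\in F$ \tbf{heavy} in position $i$ if more than $R^{-13}|U|$ vertices of $U$ have $i$th label $x$.

\medskip\noindent
\tbf{Case 1} (Some position $j$ is not clean for $U$, and at least $|U|/(2m)$ vertices of $U$ have a heavy $j$th label).

Let $X$ be the set of heavy labels in position $j$, so that $|X|\le R^{13}$. Weight each $x\in X$ by the number of vertices of $U$ with $j$th label $x$, and let $X^*$ be given by Lemma \ref{lem:clean}. Then $U^*=\{v\in U:f_j(v)\in X^*\}$ has at least $|U|/(112m)$ vertices. Position $j$ is clean for $U^*$, and all of $U^*$ obeys the constant rule with value $X^*$.

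\medskip\noindent
\tbf{Case 2} (There is no such position).

Delete every vertex that has a heavy label in a position that is not clean for $U$. The remaining set $U'$ satisfies $|U'|\ge|U|/2\ge2$. Say that two vertices \tbf{clash} if their labels conflict in some position. Clean positions cause no clashes within $U'$, and in the other positions no label used by $U'$ is heavy. Therefore
\begin{equation}\label{eq:clash}
\text{each vertex of $U'$ clashes with at most $mR^{-5}|U|$ vertices of $U'$.}
\end{equation}

Starting from $U'$, go through the positions in order, and each time keep only the strings with the more common digit, breaking ties arbitrarily. Exactly one string survives. So in some position $j$ we discard at least $(|U'|-1)/m\ge|U|/(4m)$ strings, and keep at least as many. Let $P_0$ and $P_1$ be these two sets. Every string of $P_0$ first differs from every string of $P_1$ in position $j$.

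Order $U$ so that all arcs go forward, and take the shortest initial segment that contains at least half of $P_0$ or at least half of $P_1$. Let $P$ be the part of that set inside the segment, and let $Q$ be the part of the other set outside the segment. Then $|P|,|Q|\ge|U|/(8m)$, and no arc goes from $Q$ to $P$. Position $j$ is settled for $P$ and for $Q$, but not for $U$.

If $f_j$ takes at most $q/R$ values on $P$, then we take $U^*=P$ and a constant rule. Otherwise choose $P'\subseteq P$ consisting of exactly $q/R$ vertices with distinct $j$th labels, and put
\[
Z=\{(f_1(u),\dots,f_j(u)):u\in P'\}.
\]
By \eqref{eq:clash} and $R\ge16m^2$, the number of clashing pairs in $P'\times Q$ is at most
\[
\frac qR\cdot mR^{-5}\cdot8m|Q|\le\frac{q}{R^5}\cdot\frac{|Q|}{2}.
\]
Let $U^*$ be the set of vertices of $Q$ that clash with at most $q/R^5$ vertices of $P'$. Then $|U^*|\ge|Q|/2\ge|U|/(16m)$.

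It remains to check that each $v\in U^*$ obeys the rule defined by $Z$. Put $g=(f_1(v),\dots,f_{j-1}(v))$. If $u\in P'$ and $f_j(v)\to f_j(u)$, then the labels of $u$ and $v$ conflict in a position before $j$, because $v\to u$ is not an arc of $H$. Thus $f_j(v)\in T_Z(g)$.

Moreover, each $x\in T_Z(g)$ either sends no arc to $f_j(P')$, or sends an arc to $f_j(u)$ for some $u\in P'$ that clashes with $v$. By Lemma \ref{lem:expander}(ii), fewer than $q/R$ labels are of the first kind. By Lemma \ref{lem:expander}(i), at most $R^4\cdot q/R^5$ are of the second kind. So $|T_Z(g)|\le2q/R$, and $v$ obeys the rule.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:acyclic}]
Suppose that $H$ has an acyclic set of size at least $q^2(112m)^{2\ell}$. Apply Lemma \ref{lem:step} to it $2\ell$ times in succession. The final set has at least $q^2$ vertices, and they obey all the rules obtained along the way. A position can become clean only once and settled only once, so these rules involve at least $\ell$ distinct positions. This contradicts Lemma \ref{lem:labels}. Therefore
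\[
\log_2a(H)\le60\log_2R+2\ell\log_2(112m)=O\left(\sqrt{m\log m}\right).
\]
By Observation \ref{obs:free}, this proves the theorem for $N=2^m$. For other $N$, take $m=\lceil\log_2N\rceil$ and pass to an induced subdigraph.
\end{proof}

\section{Dominating sets and monochromatic covers}\label{sec:main}

\subsection{Upper bound on the cover number}

\begin{theorem}\label{thm:upper}
Let $\beta\ge1$ be an integer, let $d=\lfloor\log_2\beta\rfloor+1$, and let $n=8(12\beta)^{2d}$. Then $h(\beta)\le(n^2+n)^d$.
\end{theorem}

Fix a $C_3$-free multipartite digraph $D$ on a vertex set $V$ with no scattered set of size $\beta+1$. Call $X\subseteq V$ \tbf{$L$-hard} if there is no $S\subseteq V$ with $|S|\le L$ and $X\subseteq\cl(S)$. For $0\le j\le d$ put
\[
\delta_j=(12\beta)^{j-d}\qquad\text{and}\qquad L_j=(n^2+n)^j,
\]
and note that $n=8/\delta_0^2$. It is important in the next lemma that the random set is chosen without knowing $U$.

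\begin{lemma}\label{lem:double}
Let $0\le j\le d$, and let $X$ be $L_j$-hard. Then there are a probability distribution $\mu$ on $X$ and a random set $T\subseteq X$ with $|T|\le L_j$ such that the following holds. For every $U\subseteq X$ with $\mu(U)\ge\delta_j$, the set $T\cap U$ contains a scattered set of size $2^j$ with probability at least $1/2$.
\end{lemma}

\begin{proof}
We use induction on $j$. For $j=0$, the set $X$ is nonempty. Choose $x\in X$, put all the weight on $x$, and let $T=\{x\}$. Now suppose that the lemma holds for some $j<d$, and let $X$ be $L_{j+1}$-hard.

\medskip\noindent
\tbf{Step 1:} We define $\mu$ and $T$. Let $\mathcal S$ be the family of subsets of $X$ of size at most $nL_j$. For each $S\in\mathcal S$, the set $X\setminus\cl(S)$ is $L_j$-hard, since $nL_j+L_j\le L_{j+1}$. Apply the induction hypothesis to it. Let $\mu_S$ be the resulting distribution, extended by zero to $X$, and let $\pi_S$ be the law of the resulting random set.

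Given a distribution $\rho$ on $\mathcal S$, a \tbf{$\rho$-pair} $(S,Y)$ is obtained by drawing $S$ from $\rho$ and then $Y$ from $\pi_S$. We always have $|Y|\le L_j$ and $Y\subseteq X\setminus\cl(S)$. Let $\Phi(\rho)$ be the law of $Y_1\cup\dots\cup Y_n$, where $(S_1,Y_1),\dots,(S_n,Y_n)$ are independent $\rho$-pairs. Then $\Phi$ is a polynomial map from the simplex of distributions on $\mathcal S$ to itself. By Brouwer's theorem, we may fix $\rho$ with $\Phi(\rho)=\rho$.

Put $\mu=\sum_{S\in\mathcal S}\rho(S)\mu_S$. Let $T$ be the union of the sets $S\cup Y$ over $n$ independent $\rho$-pairs. Then $|T|\le n(nL_j+L_j)=L_{j+1}$.

\medskip\noindent
\tbf{Step 2:} We verify the required property. Say that a set is \tbf{good for $W$} if it contains a scattered subset of $W$ of size $2^j$. Let $W\subseteq X$ satisfy $\mu(W)\ge2\delta_j$, and let $(S,Y)$ be a $\rho$-pair. The variable $\mu_S(W)$ lies in $[0,1]$ and has mean at least $2\delta_j$, so it is at least $\delta_j$ with probability at least $\delta_j$. By the induction hypothesis,
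\begin{equation}\label{eq:Y}
\mathbb P[Y\text{ is good for }W]\ge\delta_j/2.
\end{equation}
Since $\Phi(\rho)=\rho$, the set $S$ is distributed as a union of $n$ independent copies of $Y$. Hence
\begin{equation}\label{eq:S}
\mathbb P[S\text{ is not good for }W]\le(1-\delta_j/2)^n\le e^{-4/\delta_0}\le\delta_j/4.
\end{equation}

Now let $U\subseteq X$ with $\mu(U)\ge\delta_{j+1}=12\beta\delta_j$. Lemma \ref{lem:pair} gives $A,B\subseteq U$ with $\mu(A),\mu(B)\ge2\delta_j$ and no arc from $B$ to $A$. By \eqref{eq:Y} and \eqref{eq:S}, with probability at least $\delta_j/4$ the set $S$ is good for $A$ and the set $Y$ is good for $B$.

In that event, take scattered sets $I\subseteq S\cap A$ and $I'\subseteq Y\cap B$ of size $2^j$. Since $I'$ avoids $\cl(S)$, no class meets both $I$ and $I'$, and no arc goes from $I$ to $I'$. By the choice of $A$ and $B$, no arc goes from $I'$ to $I$. So $I\cup I'$ is a scattered subset of $U$ of size $2^{j+1}$. The probability that this happens for none of the $n$ pairs forming $T$ is at most $(1-\delta_j/4)^n\le e^{-2}<1/2$.
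\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
If $V$ were $L_d$-hard, then Lemma \ref{lem:double} with $j=d$ and $U=X=V$ would give a scattered set of size $2^d>\beta$. So $V=\cl(S)$ for some $S$ with $|S|\le L_d$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The middle inequality is Observation \ref{obs:domgc}. For the upper bound, apply Theorem \ref{thm:upper} with $\beta=\alpha$. We have $d=O(\log\alpha)$ and $\log n=O(\log^2\alpha)$, so $\log h(\alpha)=O(\log^3\alpha)$. Observation \ref{obs:gch} then gives the bound on $\gc(\alpha)$.

For the lower bound, let $K\ge1$ be as in Theorem \ref{thm:acyclic}, and put
\[
N=\left\lfloor\exp\left(\frac{\log^2\alpha}{2K^2\log\log\alpha}\right)\right\rfloor .
\]
For large $\alpha$ we have $\log\log N\le2\log\log\alpha$, and so $K\sqrt{\log N\log\log N}\le\log\alpha$. Theorem \ref{thm:acyclic} gives a $C_3$-free digraph $H$ on $N$ vertices with $a(H)\le\alpha$. By Example \ref{ex:blowup}, $\dom(\alpha)\ge N$.
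\end{proof}

\section{Open problems}\label{sec:open}

Theorem \ref{thm:main} does not determine the power of $\log\alpha$ in the exponent. By Observation \ref{obs:EH}, Example \ref{ex:blowup} cannot give more than $\exp(O(\log^2\alpha))$. The third logarithm in the upper bound arises because each round of Lemma \ref{lem:double} multiplies the sample size by $\exp(\Theta(\log^2\alpha))$.

\begin{problem}
Is $\gc(\alpha)\le\exp(O(\log^2\alpha))$?
\end{problem}

A smaller gap remains between Theorem \ref{thm:acyclic} and Observation \ref{obs:EH}.

\begin{problem}
Does every $C_3$-free digraph on $N$ vertices have an acyclic set of size $\exp(\Omega(\sqrt{\log N\log\log N}))$?
\end{problem}

Finally, Observation \ref{obs:free} relies on the fact that splitting a triangle into two nonempty parts leaves one vertex alone. This is false for longer cycles.

\begin{problem}
Is there an integer $g$ such that the domination number of digraphs with no directed cycle of length at most $g$ is bounded by a polynomial in their independence number?
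\end{problem}

\end{document}
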